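\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}

\def\la{\lambda}
\def\si{\sigma}
\def\io{\iota}
\def\de{\partial}
\def\sz{\operatorname{sz}}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cK{\mathcal K}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\cY{\mathcal Y}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{alg}[theorem]{Procedure}

\begin{document}

\title[A direct Rogers-Ramanujan bijection]{A direct Rogers-Ramanujan bijection and \\ bijections for the generalized identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give direct bijections for both Rogers-Ramanujan identities. They are insertion algorithms with two bumping rules, and they use neither signs nor the involution principle. On a partition of $n$ they perform $O(n\log n)$ bumps on average. They also prove two finite identities of Stanton. For the whole family of Andrews' generalized Rogers-Ramanujan identities we construct bijections which use the involution principle once, but run in polynomial time on average.
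\end{abstract}

\maketitle

\section{Introduction}

For $b=1,2$, the Rogers-Ramanujan identities
$$
\sum_{m=0}^\infty \frac{q^{m^2+(b-1)m}}{(q)_m} \ = \ \prod_{i=0}^\infty \frac{1}{(1-q^{5i+b})(1-q^{5i+5-b})}
$$
say that two sets of partitions of $n$ have the same size. One consists of the partitions whose parts are at least $b$ and differ by at least $2$. The other consists of the partitions into parts congruent to $\pm b$ modulo $5$. The identities are the case $k=2$, $a=3-b$ of Andrews' generalization~\cite{And74}: for $1\le a\le k$,
\begin{equation}\label{eqn:AG}
\sum_{n_1,\dots,n_{k-1}\ge0}\frac{q^{N_1^2+\dots+N_{k-1}^2+N_a+\dots+N_{k-1}}}{(q)_{n_1}\cdots(q)_{n_{k-1}}} \ = \prod_{n\not\equiv0,\pm a \ (\mathrm{mod}\ 2k+1)}\frac1{1-q^n}\,,
\end{equation}
where $N_j=n_j+\dots+n_{k-1}$.

Boulet~\cite{Bou}, extending work with Pak~\cite{BP}, gave a combinatorial proof of~(\ref{eqn:AG}) for $a=k$. It combines two bijections with an alternating sum and Jacobi's triple product identity. She left open the other values of $a$, including the second Rogers-Ramanujan identity. Behind this work lies the older problem, recorded in~\cite{BP,Pak06}, of matching the two sets above by a direct bijection. The bijections of Garsia and Milne~\cite{GM} and of Bressoud and Zeilberger~\cite{BZ82,BZ89} obtain the matching by iterating sign-reversing involutions on much larger sets. Our main result is a direct bijection.

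\begin{theorem}\label{thm:RR}
For $b=1,2$, Procedure~\ref{alg:RR} is a bijection from the partitions of $n$ whose parts are at least $b$ and differ by at least $2$ to the partitions of $n$ into parts congruent to $\pm b$ modulo $5$. Averaged over its inputs of size $n$, it performs at most $n(1+\log n)$ bumps.
\end{theorem}

The procedure inserts the parts one at a time, and a part being inserted may bump an earlier one. No signed object appears in the construction or in the proof, nothing is cancelled, and no partition identity is assumed.

The same tools reach every case of~(\ref{eqn:AG}). Let $\cA_n$ be the set of partitions of $n$ whose successive ranks lie in $[2-a,\,2k-1-a]$, and let $\cB_n$ be the set of partitions of $n$ into parts not congruent to $0,\pm a$ modulo $2k+1$. The equality $|\cA_n|=|\cB_n|$ is Andrews' successive rank theorem~\cite{And72}. It is a form of~(\ref{eqn:AG}): Burge~\cite{Bur81,Bur82} (see also~\cite{Bre}) showed by explicit correspondences that $\sum_n|\cA_n|q^n$ is the left hand side of~(\ref{eqn:AG}).

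\begin{theorem}\label{thm:AG}
Let $k\ge2$ and $1\le a\le k$. The construction of section~\ref{secGen} gives a bijection $\cA_n\to\cB_n$ whose running time, averaged over $\cA_n$, is $n^{O(k)}$.
\end{theorem}

This too proves the identity rather than assuming it. It is weaker than Theorem~\ref{thm:RR} in that it uses the involution principle once, on a set which is larger than $\cA_n$ only by a polynomial factor. In both theorems the bounds are averages, and we do not prove a polynomial bound in the worst case.

\subsection{Notation}
We write $(x;q)_m=\prod_{i=0}^{m-1}(1-xq^i)$ and $(q)_m=(q;q)_m$. A partition $\la=(\la_1\ge\la_2\ge\cdots)$ has size $|\la|$, has $\ell(\la)$ non-zero parts, and has conjugate $\la'$. For each $i$ with $\la_i\ge i$ it has an arm $\la_i-i$, a leg $\la'_i-i$, and a successive rank $\la_i-\la_i'$. Let $\cR_j$ be the set of partitions whose parts are at least $j$ and differ by at least $2$. Inequalities between power series are meant coefficientwise.

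\subsection{Stanton's five-fold sums}
Starting from a quintic transformation of Garrett, Ismail and Stanton~\cite{GIS}, Stanton~\cite{Sta} recently proved that, for $a=1,2$ and $b=3-a$,
\begin{equation}\label{eqn:Stanton}
\sum_{m=0}^N\frac{q^{m^2+(b-1)m}}{(q)_m} \ = \sum_{n_0+\dots+n_4=N}\frac{q^{\sum_i e_in_i+5\sum_in_in_{i+a}}}{(q^5;q^5)_{n_0}\cdots(q^5;q^5)_{n_4}}\,.
\end{equation}
Here indices are read modulo $5$, and $(e_0,\dots,e_4)$ is $(0,1,2,3,4)$ for $a=2$ and $(0,6,2,3,4)$ for $a=1$. He observed that two of the five indices vanish as $N\to\infty$, and that a Durfee rectangle bijection turns the remaining three into the Rogers-Ramanujan product. He then asked for a bijective proof of the case $a=2$ of~(\ref{eqn:Stanton}). Theorem~\ref{thm:finite} gives such a proof in both cases.

\subsection{Outline of our proof}
Section~\ref{secTools} introduces configurations, which are the objects counted on the right of~(\ref{eqn:Stanton}), and the operations on them. In section~\ref{secDef} we define insertion and determine its image. In section~\ref{secBij} we assemble the bijections and count their bumps. Section~\ref{secGen} replaces the five residue classes by the chords of a $(2k+1)$-gon and proves Theorem~\ref{thm:AG}. The last two sections discuss related work and what remains open.

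\section{Basic Tools: Placing and Splitting}\label{secTools}

\subsection{Placing and removing a letter}

\begin{defn}
An {\em alphabet} of modulus $M$ consists of finitely many {\em colours}, some pairs of distinct colours being declared to {\em clash}. Each colour has a doubly infinite sequence of {\em letters}, whose sizes $\sz(u)$ are integers increasing in steps of $M$. Two letters clash if their colours do.

A {\em configuration} $\pi$ is a finite multiset of letters. It has $\ell(\pi)$ letters, and its {\em weight} is
$$
|\pi|=\sum_{u\in\pi}\sz(u)+M\cdot\#\{\text{clashing pairs in }\pi\}\,.
$$
\end{defn}

To {\em raise} or {\em lower} a letter is to replace it by the next or the previous letter of its colour.

\begin{alg}[Placing and removing]
To obtain $\io_u\pi$, lower every letter of $\pi$ that clashes with $u$, and then adjoin $u$. If $u\in\pi$, then to obtain $\de_u\pi$, delete one copy of $u$ and raise every letter that clashes with $u$.
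\end{alg}

These operations are inverse to each other. Each lowered letter loses $M$ and gains one clash, so $|\io_u\pi|=|\pi|+\sz(u)$.

A {\em floor} $e$ is a choice of one letter from each colour. Let $\cC(e)$ be the set of configurations with no letter below the floor letter of its colour. Sorting $\cC(e)$ by whether a given floor letter occurs gives the following.

\begin{obs}\label{obs}
Let $u\in e$. Form $e'$ from $e$ by raising $u$, and form $e''$ from $e$ by raising the letters that clash with $u$. Then
$$
\cC(e)=\cC(e')\sqcup\io_u\,\cC(e'')\,.
$$
\end{obs}

\subsection{Splitting}
Fix a floor and three colours $x,y,w$. List their letters from the floor upwards as $x_0,x_1,\dots$, as $y_0,y_1,\dots$, and as $w_0,w_1,\dots$. We make three assumptions.
\begin{itemize}
\item The sizes of $x_0$ and $y_0$ are positive and add up to the size of $w_0$.
\item The colour $x$ clashes with $y$, and $w$ clashes with neither.
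\item Every other colour either clashes with $w$ and with exactly one of $x,y$, or clashes with none of the three.
\end{itemize}

\begin{alg}[Splitting]\label{alg:split}
Let $x_{i_1},\dots,x_{i_l}$, with $i_1\le\dots\le i_l$, be the letters of colour $x$ in a configuration. Raise each letter of colour $y$ a total of $l$ times. Then replace each letter $w_t$ by the two letters $x_{t-j}$ and $y_j$, where $j=\#\{r: i_r+r\le t\}$.
\end{alg}

\begin{lemma}\label{lem:split}
Splitting is a weight-preserving bijection from the configurations above the floor to those of the alphabet in which the colour $w$, and the clash between $x$ and $y$, have been deleted.
\end{lemma}

\begin{proof}
We build the inverse in steps. A {\em state at time $t$} consists of integers $i,j\ge0$ with $i+j=t$, a {\em record}, and a {\em stock}. The record is a multiset of $j$ letters from $x_0,\dots,x_i$. The stock is a finite multiset of letters from $x_i,x_{i+1},\dots$ and $y_j,y_{j+1},\dots$.

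The {\em merging step} at time $t$ takes as many pairs $\{x_i,y_j\}$ as possible from the stock and emits one $w_t$ for each pair. If no $x_i$ is left in the stock, it increases $i$. Otherwise it moves one $x_i$ to the record and increases $j$. The second case occurs exactly when the new record contains $x_i$ for the new value of $i$. So the step is a bijection from states at time $t$ to pairs consisting of a state at time $t+1$ and a number of emitted letters. It preserves the sum of the sizes.

A state at time $0$ is an arbitrary multiset of letters of colours $x$ and $y$. If the sizes add up to at most $n$ and $t>2n$, then $j\le n<i$. The state is then just a multiset of $j$ letters of colour $x$ together with letters of colour $y$ at or above $y_j$, and nothing more is emitted. Lowering each of the latter $j$ times gives an arbitrary configuration of the same weight in the clashing colours $x,y$.

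The $r$th letter $x_{i_r}$ of the record enters it at time $i_r+r-1$. Hence $j=\#\{r:i_r+r\le t\}$ at time $t$, and splitting undoes the merging steps. Finally, the number of letters of colour $x$ or $w$ is preserved, and so is the number of colour $y$ or $w$. By the third assumption, the number of clashes with other colours does not change.
\end{proof}

\section{Definition of insertion}\label{secDef}

In this section and the next, $a\in\{1,2\}$ and $b=3-a$. The letters are the integers, each being its own size, and the colours are the residue classes modulo $M=5$. Two letters clash when their difference is $\pm a$ modulo $5$. Write $\langle e_0,\dots,e_4\rangle_j$ for the set of configurations above the floor $\{j+e_0,\dots,j+e_4\}$. For $j\ge0$ put
$$
\begin{array}{lll}
\cF_j=\langle0,1,2,3,4\rangle_j\,, & \cE_j=\langle0,1,7,8,4\rangle_j & \text{if } a=2\,,\\[1mm]
\cF_j=\langle0,6,2,3,4\rangle_j\,, & \cE_j=\langle0,11,2,3,9\rangle_j & \text{if } a=1\,.
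\end{array}
$$
The right hand side of~(\ref{eqn:Stanton}) enumerates the configurations in $\cF_0$ with $N$ letters. Insertion comes from comparing two decompositions of $\cF_j$.

\begin{lemma}\label{lem:decomp}
If $a=2$, then
\begin{align}
\cF_j&=\io_j\cE_j\ \sqcup\ \cF_{j+1}\,,\label{eqn:out2}\\
\cF_j&=\io_{j+3}\cF_{j+2}\ \sqcup\ \io_{j+2}\cE_{j+1}\ \sqcup\ \cE_j\,.\label{eqn:in2}
\end{align}
If $a=1$, then
\begin{align}
\cF_j&=\io_j\cE_j\ \sqcup\ \io_{j+3}\cF_{j+3}\ \sqcup\ \cF_{j+2}\,,\label{eqn:out1}\\
\cF_j&=\io_{j+4}\cF_{j+2}\ \sqcup\ \io_{j+6}\cF_{j+3}\ \sqcup\ \cE_j\,.\label{eqn:in1}
\end{align}
\end{lemma}

\begin{proof}
Each formula is one or two applications of Observation~\ref{obs}. In the table, letters are given relative to $j$, and a second application is made to the set $\cC(e')$ left by the first.
$$
\begin{array}{c|c|l|l}
 & u & \cC(e'') & \cC(e')\\ \hline
(\ref{eqn:out2}) & 0 & \langle0,1,7,8,4\rangle_j=\cE_j & \langle5,1,2,3,4\rangle_j=\cF_{j+1}\\ \hline
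(\ref{eqn:in2}) & 3 & \langle5,6,2,3,4\rangle_j=\cF_{j+2} & \langle0,1,2,8,4\rangle_j\\
 & 2 & \langle5,1,2,8,9\rangle_j=\cE_{j+1} & \langle0,1,7,8,4\rangle_j=\cE_j\\ \hline
(\ref{eqn:out1}) & 0 & \langle0,11,2,3,9\rangle_j=\cE_j & \langle5,6,2,3,4\rangle_j\\
 & 3 & \langle5,6,7,3,9\rangle_j=\cF_{j+3} & \langle5,6,2,8,4\rangle_j=\cF_{j+2}\\ \hline
(\ref{eqn:in1}) & 4 & \langle5,6,2,8,4\rangle_j=\cF_{j+2} & \langle0,6,2,3,9\rangle_j\\
 & 6 & \langle5,6,7,3,9\rangle_j=\cF_{j+3} & \langle0,11,2,3,9\rangle_j=\cE_j
\end{array}
$$
This gives the four formulas.
\end{proof}

\begin{alg}[Insertion]\label{alg:T}
For $\pi\in\cF_j$, define $T_j\pi$ by the first rule that applies. If $a=2$,
$$
T_j\pi=\begin{cases}
T_{j+1}T_{j+2}\,\de_{j+3}\pi & \text{if } j+3\in\pi\,,\\
T_{j+1}\,\io_{j+1}\,\de_{j+2}\pi & \text{if } j+2\in\pi\,,\\
\io_j\pi & \text{otherwise.}
\end{cases}
$$
If $a=1$,
$$
T_j\pi=\begin{cases}
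T_{j+2}T_{j+2}\,\de_{j+4}\pi & \text{if } j+4\in\pi\,,\\
\io_{j+3}\,T_{j+3}\,\de_{j+6}\pi & \text{if } j+6\in\pi\,,\\
\io_j\pi & \text{otherwise.}
\end{cases}
$$
Each use of one of the first two rules is called a {\em bump}.
\end{alg}

In words, we place $j$ unless this would push a letter below the floor. In that case we remove the offending letter and put in two letters which are closer together and have the same sum. For example, when $a=2$,
$$
T_1\{4,5\}=T_2T_3\{5\}=T_2T_4\{4\}=T_2\{4,4\}=T_3\{3,4\}=\{3,3,4\}\,.
$$

\begin{prop}\label{prop:T}
The map $T_j:\cF_j\to\cF_j$ is well-defined and injective. It adds one letter and adds $j$ to the weight. The sets $\cG_j=\cF_j\smallsetminus T_j\cF_j$ satisfy
\begin{align}
\cG_j&=\cG_{j+1}\ \sqcup\ T_{j+1}\cG_{j+2} && \text{if } a=2\,,\label{eqn:G2}\\
\cG_j&=\cG_{j+2}\ \sqcup\ T_{j+2}\cG_{j+2}\ \sqcup\ \io_{j+3}\cG_{j+3} && \text{if } a=1\,.\label{eqn:G1}
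\end{align}
\end{prop}

\begin{proof}
We prove the first two sentences by induction on $|\pi|$, for all $j\ge0$ at once. The three rules apply on the three pieces of~(\ref{eqn:in2}) or~(\ref{eqn:in1}), in that order. By Lemma~\ref{lem:decomp} and the inductive hypothesis, each map $T_i$ on the right hand side of a rule is applied to an element of $\cF_i$ of weight less than $|\pi|$. So the recursion terminates, each rule is injective, and the weight and the number of letters change as claimed. It remains to see that the three rules have disjoint images in $\cF_j$.

If $a=2$, the third rule has image $\io_j\cE_j$. The first two end by applying the injection $T_{j+1}$ to the sets $T_{j+2}\cF_{j+2}$ and $\io_{j+1}\cE_{j+1}$, which are disjoint subsets of $\cF_{j+1}$ by~(\ref{eqn:out2}). Their images are therefore disjoint, and they lie in $\cF_{j+1}$, which is the complement of $\io_j\cE_j$. If $a=1$, the three images lie in the three different pieces of~(\ref{eqn:out1}). This completes the induction.

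For $a=2$ we have found that
$$
T_j\cF_j=\io_j\cE_j\sqcup T_{j+1}\bigl(\io_{j+1}\cE_{j+1}\sqcup T_{j+2}\cF_{j+2}\bigr)=\io_j\cE_j\sqcup T_{j+1}\bigl(\cF_{j+1}\smallsetminus\cG_{j+2}\bigr)\,.
$$
Taking complements in~(\ref{eqn:out2}) gives~(\ref{eqn:G2}). For $a=1$,
$$
T_j\cF_j=\io_j\cE_j\sqcup\io_{j+3}T_{j+3}\cF_{j+3}\sqcup T_{j+2}T_{j+2}\cF_{j+2}\,,
$$
and taking complements in~(\ref{eqn:out1}) gives~(\ref{eqn:G1}).
\end{proof}

\section{The bijections}\label{secBij}

\subsection{Partitions with at most $N$ parts}
Let $\la\in\cR_b$ have at most $N$ parts, with $\la_i=0$ for $i>\ell(\la)$. Put $X_i=T_{\la_i}$, except that $X_i=\io_{\la_i}$ when $a=1$ and $\la_i-\la_{i+1}$ is odd. Define
$$
\Theta^N(\la)=X_N\cdots X_2X_1\,\varnothing\,.
$$

\begin{theorem}\label{thm:finite}
The map $\Theta^N$ is a bijection from the partitions in $\cR_b$ with at most $N$ parts to the configurations in $\cF_0$ with exactly $N$ letters, and $|\Theta^N(\la)|=|\la|$. In particular~(\ref{eqn:Stanton}) holds.
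\end{theorem}

\begin{proof}
For $\la\in\cR_{j+b}$ with $\ell$ parts, let $\Theta_j(\la)=X_\ell\cdots X_1\varnothing$, where $X_\ell$ is chosen as if $\la_{\ell+1}$ were $j$. We claim that $\Theta_j$ is a bijection $\cR_{j+b}\to\cG_j$ which takes size to weight and parts to letters. Restrict to weights at most $n$ and use downward induction on $j$. For $j>n$ both sets contain only the empty object.

Let $a=2$. A partition in $\cR_{j+1}$ either lies in $\cR_{j+2}$, or consists of the part $j+1$ and a partition $\nu\in\cR_{j+3}$. Its image is $\Theta_{j+1}(\la)$ in the first case and $T_{j+1}\Theta_{j+2}(\nu)$ in the second. This matches~(\ref{eqn:G2}).

Let $a=1$. A partition in $\cR_{j+2}$ lies in $\cR_{j+4}$, or consists of $j+2$ and some $\nu\in\cR_{j+4}$, or consists of $j+3$ and some $\nu\in\cR_{j+5}$. The images are $\Theta_{j+2}(\la)$, $T_{j+2}\Theta_{j+2}(\nu)$ and $\io_{j+3}\Theta_{j+3}(\nu)$. This matches~(\ref{eqn:G1}) and proves the claim.

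Since $T_0$ is injective and adds a letter, every element of $\cF_0$ is uniquely of the form $T_0^m\rho$ with $m\ge0$ and $\rho\in\cG_0$. The theorem follows because $\Theta^N(\la)=T_0^{N-\ell(\la)}\Theta_0(\la)$.
\end{proof}

The inverse is just as explicit. Given $\rho\in\cF_j$, the following recursion $S_j$ returns the configuration $T_j^{-1}\rho$ if there is one, and the partition $\Theta_j^{-1}\rho$ otherwise. Below, $\si$ and $\tau$ denote configurations and $\nu$ denotes a partition. If $\rho$ is empty, return the empty partition. If $j\in\rho$, return $\de_j\rho$. Otherwise proceed as follows.
\begin{itemize}
\item For $a=2$, compute $S_{j+1}\rho$ and return it if it is a partition. If it is $\si$ and $j+1\in\si$, return $\io_{j+2}\de_{j+1}\si$. If it is $\si$ and $j+1\notin\si$, return $\io_{j+3}\tau$ or $\nu\cup(j+1)$, according as $S_{j+2}\si$ is $\tau$ or $\nu$.
\item For $a=1$ and $j+3\in\rho$, return $\io_{j+6}\tau$ or $\nu\cup(j+3)$, according as $S_{j+3}\de_{j+3}\rho$ is $\tau$ or $\nu$.
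\item For $a=1$ and $j+3\notin\rho$, compute $S_{j+2}\rho$ and return it if it is a partition. If it is $\si$, return $\io_{j+4}\tau$ or $\nu\cup(j+2)$, according as $S_{j+2}\si$ is $\tau$ or $\nu$.
\end{itemize}
To invert $\Theta^N$, apply $S_0$ until a partition appears.

\subsection{The Rogers-Ramanujan bijection}

\begin{alg}\label{alg:RR}
Let $\la\in\cR_b$ be a partition of $n$.
\begin{enumerate}
\item Compute $\Theta^n(\la)$ and delete its zeros.
\item Apply splitting with $x_i=b+5i$, \ $y_j=5-b+5j$, \ $w_t=5+5t$.
\end{enumerate}
The resulting letters are the parts of the image of $\la$.
\end{alg}

We give an example before the proof. Let $a=2$ and $\la=(7,3)$. Then $T_3T_7\varnothing=\{3,7\}$, and four applications of $T_0$ give
$$
\{3,7\}\to\{1,2,7\}\to\{1,1,1,7\}\to\{0,1,1,1,2\}\to\{1,1,1,1,1,5\}\,.
$$
The remaining applications only add zeros. Splitting replaces $5$ by $1$ and $4$, so the image is $(4,1^6)$. Here are both bijections for $n=10$.
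$$
\begin{array}{l|l|l}
b=1 & \text{step (1)} & \text{step (2)}\\ \hline
(10) & \{10\} & (6,4)\\
(9,1) & \{1,4\} & (9,1)\\
(8,2) & \{1^4,6\} & (6,1^4)\\
(7,3) & \{1^5,5\} & (4,1^6)\\
(6,4) & \{5,5\} & (4,4,1,1)\\
(6,3,1) & \{1^{10}\} & (1^{10})
\end{array}
\qquad
\begin{array}{l|l|l}
b=2 & \text{step (1)} & \text{step (2)}\\ \hline
(10) & \{10\} & (7,3)\\
(8,2) & \{5,5\} & (3,3,2,2)\\
(7,3) & \{2,3\} & (8,2)\\
(6,4) & \{2^5\} & (2^5)
\end{array}
$$

\begin{proof}[Proof of Theorem~\ref{thm:RR}: bijectivity]
A partition of $n$ has at most $n$ parts. So by Theorem~\ref{thm:finite}, $\Theta^n$ matches our inputs with the configurations $\pi\in\cF_0$ satisfying $\ell(\pi)=|\pi|=n$.

Such a $\pi$ has no letter $v\equiv\pm a \pmod 5$. Indeed, we would have $v\ge2$, and each of the other $n-1$ letters would add at least $1$ to the weight, either by its size or, if it is zero, by its clash with $v$. Deleting the zeros therefore leaves a configuration of weight $n$ whose letters are positive and congruent to $0$ or $\pm b$. Conversely, every such configuration has at most $n$ letters and can be padded with zeros in one way.

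Among the three remaining colours, the only clash is between $b$ and $-b$, since $2b\equiv\pm a$. By Lemma~\ref{lem:split}, step~(2) is a bijection onto the partitions of $n$ into parts congruent to $\pm b$.
\end{proof}

\subsection{The number of bumps}

\begin{proof}[Proof of Theorem~\ref{thm:RR}: the bound]
For $\rho\in\cF_j$ define $c_j(\rho)$ as follows. If $\rho=T_j\pi$, it is the number of bumps made in computing $\rho$ from $\pi$. If $\rho=\Theta_j(\la)$, it is the number made in computing $\rho$ from $\la$. Let
$$
U_j=\sum_{\rho\in\cF_j}c_j(\rho)\,q^{|\rho|}\,,\qquad G_j=\sum_{\rho\in\cG_j}q^{|\rho|}\,.
$$
We have $c_j(\rho)=0$ when $j\in\rho$, so $U_0$ has finite coefficients. The configurations $T_0^m\Theta_0(\la)$ are distinct. Hence the total number of bumps over all inputs of size $n$ is at most the coefficient of $q^n$ in $U_0$. Note also that $\cF_t$ has generating function $G_t/(1-q^t)$ for $t\ge1$.

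Let $a=2$ and $\rho\in\cF_{j+1}$. If $\rho\in\cG_{j+1}$, then $c_j(\rho)=c_{j+1}(\rho)$. If $\rho=T_{j+1}\si$, then $c_j(\rho)$ is $c_{j+1}(\rho)$, plus $c_{j+2}(\si)$ if $\si\in\cF_{j+2}$, plus $1$ if $\si\notin\cG_{j+2}$. Therefore
$$
U_j\le U_{j+1}+q^{j+1}U_{j+2}+\frac{q^{j+1}}{1-q^{j+1}}\,G_{j+1}\,.
$$

Let $a=1$. If $\rho\in\cG_{j+2}$, then $c_j(\rho)=c_{j+2}(\rho)$. If $\rho=T_{j+2}\si$, then $c_j(\rho)$ is $c_{j+2}(\rho)+c_{j+2}(\si)$, plus $1$ if $\si\notin\cG_{j+2}$. If $\rho=\io_{j+3}\si$ with $\si\in\cF_{j+3}$, it is $c_{j+3}(\si)$, plus $1$ if $\si\notin\cG_{j+3}$. Therefore
$$
U_j=(1+q^{j+2})U_{j+2}+q^{j+3}U_{j+3}+\sum_{t=j+2}^{j+3}\frac{q^{t}}{1-q^{t}}\;q^tG_t\,.
$$

In both cases, comparison with~(\ref{eqn:G2}) or~(\ref{eqn:G1}) and downward induction on $j$, modulo $q^{n+1}$, give
$$
U_j\le G_j\sum_{t>j}\frac{q^t}{1-q^t}\,.
$$
Let $R(n)$ be the number of partitions of $n$ in $\cR_b$. Enlarging the first part shows that $R(m)\le R(n)$ whenever $m\le n$ and $n\ge b$. So the total number of bumps is at most
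$$
R(n)\sum_{t=1}^n\lfloor n/t\rfloor\ \le\ R(n)\,n(1+\log n)\,.\qedhere
$$
\end{proof}

\section{The generalized Rogers-Ramanujan identities}\label{secGen}

Now let $k\ge2$, $1\le a\le k$ and $M=2k+1$. Write $\cA=\bigcup_n\cA_n$ and $\cB=\bigcup_n\cB_n$.

We use a new alphabet. Its letters are the pairs of integers $(i,j)$ with $i<j<i+M$, and $\sz(i,j)=i+j-a$. The colour of $(i,j)$ is the chord $\{i,j\}$ of a polygon with vertices $\mathbb Z/M$, so raising takes $(i,j)$ to $(j,i+M)$. Two colours clash when the chords cross in the interior of the polygon.

A letter is a {\em side} if $j-i$ is $1$ or $M-1$. Sides clash with nothing. Since $M$ is odd, every integer is the size of exactly one side.

Order pairs componentwise. For $s=(i,j)\ge(0,a)$, let $\cK_s=\cK_{ij}$ be the set of configurations all of whose letters are $\ge s$, and let $\cY_s\subset\cK_s$ consist of those without sides. Their generating functions $K_s$ and $Y_s$ give $\pi$ the weight $z^{\ell(\pi)}q^{|\pi|}$.

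Let $s=(i,j)$ be a letter of size $h$. Call $t\ge h$ a {\em gap} of $s$ if the side of size $t$ is not $\ge s$. Counting the two kinds of sides separately, the number of gaps is
$$
\lfloor(j-i-1)/2\rfloor+\lfloor(M-1-j+i)/2\rfloor=k-1\,.
$$
Put
\begin{equation}\label{eqn:W}
W_s=(zq^h;q)_\infty\,K_s=Y_s\prod_{t\text{ a gap of }s}(1-zq^t)\,.
\end{equation}

\subsection{Insertion of a chord}

\begin{lemma}\label{lem:mu}
Let $(i,j)\ge(0,a)$ be a letter of size $h$. There is an explicit bijection
$$
\mu:\cK_{ij}\to\cK_{ij}\smallsetminus(\cK_{i+1,j}\cup\cK_{i,j+1})
$$
which adds one letter and adds $h$ to the weight. It leaves untouched all sides other than $(j-1,j)$ and $(i,i+M-1)$.
\end{lemma}

\begin{proof}
Let $\Gamma=\{(u,v): i\le u<j\le v<i+M\}$. These letters have distinct colours and belong to the floor of $\cK_{ij}$. Two of them clash exactly when one is {\em strictly smaller} than the other, meaning smaller in both coordinates.

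The {\em downward reading} of $\pi\in\cK_{ij}$ runs through the letters $d\in\Gamma$ in a fixed order of decreasing size, applying $\de_d$ for as long as $d$ is present. It produces a clash-free multiset $C$ of removed letters and a remainder $\si$. By Observation~\ref{obs}, this is a bijection onto the pairs $(C,\si)$ in which $\si$ lies above a certain raised floor. A floor letter $d$ is raised once for each letter of $C$ clashing with it, and once more if $d\in\Gamma$ and no letter of $C$ is strictly larger than $d$. The {\em upward reading} uses increasing size. There the extra raising occurs when no letter of $C$ is strictly smaller than $d$.

A clash-free $C$ is obtained by pairing its first coordinates, in increasing order, with its second coordinates, in decreasing order. Let $C^+$ be the clash-free multiset with one more first coordinate $i$ and one more second coordinate $j$. We claim that $C$ read downwards and $C^+$ read upwards give the same floor.

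A colour not represented in $\Gamma$ has both ends in $[i,j-1]$ or both ends in $[j,i+M-1]$. Its number of clashes with $C$ is the number of coordinates of $C$ lying strictly between its ends. Adjoining $i$ and $j$ does not change this number.

For $d=(u,v)\in\Gamma$, let $\alpha$ be the number of first coordinates of $C$ less than $u$, plus the number of second coordinates less than $v$, minus $\ell(C)$. Define $\beta$ in the same way with ``greater'' for ``less''. Then $C$ has $\max(\alpha,0)$ letters strictly smaller than $d$ and $\max(\beta,0)$ letters strictly larger. So the two readings raise $d$ by
$$
\max(\alpha,0)+\max(\beta,1)\qquad\text{and}\qquad\max(\alpha^+,1)+\max(\beta^+,0)\,,
$$
where $\alpha^+,\beta^+$ refer to $C^+$. Always $\beta^+=\beta-1$. If $u>i$ and $v>j$, then $\alpha^+=\alpha+1$. Otherwise $\alpha\le0$ and $\alpha^+\le0$. In both cases the two amounts agree, which proves the claim.

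If $\pi$ has downward reading $(C,\si)$, define $\mu(\pi)$ to be the configuration with upward reading $(C^+,\si)$. This map is injective and changes $\ell(\pi)$ and $|\pi|$ as stated. Its image consists of the configurations whose upward reading removes a letter with first coordinate $i$ and a letter with second coordinate $j$. No letter of $\Gamma$ is strictly smaller than such a letter, so the upward reading removes it exactly when it is present at the start. Hence the image is the complement of $\cK_{i+1,j}\cup\cK_{i,j+1}$. Sides are never raised or lowered, and the only sides in $\Gamma$ are the two named.
\end{proof}

\subsection{The product side}
Let $\cY^\circ$ be the set of configurations in $\cY_{0a}$ with no letter that equals $(0,a)$ or clashes with it.

\begin{lemma}\label{lem:product}
There is an explicit weight-preserving bijection between $\cY^\circ$ and the pairs consisting of a partition in $\cB$ and a partition whose parts are positive gaps of $(0,a)$.
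\end{lemma}

\begin{proof}
The chord $\{0,a\}$ cuts the polygon into pieces with vertices $0,\dots,a$ and $a,\dots,M$. Renumber the vertices of either piece as $0,\dots,p$, where $p$ is $a$ or $M-a$. For $0<u,v<p$ consider the colours
$$
y^u=\{u,p\}\,,\qquad x^v=\{0,v\}\,,\qquad w^{uv}=\{u,v\}\quad(u<v)\,.
$$
Their lowest letters $\ge(0,a)$ have sizes $u$, \ $M-p+v$ and $M-p+u+v$. The sides among these colours are $y^{p-1}$, $x^1$ and the $w^{u,u+1}$. The colours $x^v$ and $y^u$ clash when $u<v$.

First we split each $w^{uv}$ with $v-u\ge2$ into $x^v$ and $y^u$, in order of decreasing $v-u$. We must check the third assumption of Lemma~\ref{lem:split}. A surviving $w^{u'v'}$ does not have $u'\le u<v\le v'$ unless it is $w^{uv}$ itself. So it clashes with $x^v$ exactly when $u<u'<v<v'$, and with $y^u$ exactly when $u'<u<v'<v$. These are the two ways of crossing $w^{uv}$. For $v'\ne v$, the colour $x^{v'}$ still clashes with $y^u$ exactly when $u<v'<v$, which is when it crosses $w^{uv}$. The colours $y^{u'}$ are symmetric. After all the splittings, only the disjoint clashing pairs $(x^{u+1},y^u)$ remain.

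Consider the letters $\ge(0,a)$ of positive size in the colours $x^v$, $y^u$ and $\{0,a\}$, sides included. Their sizes cover a positive integer twice if it is not congruent to $0$ or $\pm a$, and once otherwise. Let $L$ be the set of those that are not sides. The sides $\ge(0,a)$ of positive size cover each positive non-gap once. Hence for each size $t$ of such a side of colour $w^{u,u+1}$ we can fix a letter $d_t\in L$ of size $t$. The sizes of the other letters of $L$ are the parts allowed in $\cB$ together with the positive gaps. It remains to match multisets of these other letters with configurations on $L$.

Start with such a multiset. Run the merging steps of Lemma~\ref{lem:split} for all the pairs $(x^{u+1},y^u)$ together, in increasing order of the size $t$ to be emitted. Each time a letter of size $t$ is emitted, put it back as a copy of $d_t$.

A step emitting size $t$ touches only letters of smaller size, so $d_t$ is absent and untouched until then. Afterwards it is a legal stock letter. Indeed, if its pair has begun merging, the next step of that pair emits a size at most $t+M$, so the current letter of its colour has size less than $t+M$, and hence at most $t$. Thus step $t$ is a bijection from the states without $d_{t'}$ for $t'\ge t$ to the states without $d_{t'}$ for $t'>t$. For large $t$ these states are arbitrary configurations on $L$, as in Lemma~\ref{lem:split}.
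\end{proof}

\subsection{Algebraic derivation}
Lemma~\ref{lem:mu} gives
\begin{equation}\label{eqn:K}
(1-zq^h)K_{ij}=K_{i+1,j}+K_{i,j+1}-K_{i+1,j+1}\,.
\end{equation}
The last term cancels the first when $j=i+1$, and the second when $j=i+M-1$. Multiplying by $(zq^{h+1};q)_\infty$ we get
$$
W_{i,i+1}=W_{i,i+2}\,,\qquad W_{i,i+M-1}=W_{i+1,i+M-1}\,,
$$
and, for $2\le j-i\le M-2$,
$$
W_{ij}-W_{i,j+1}=W_{i+1,j}-W_{i+1,j+1}+zq^{h+1}W_{i+1,j+1}\,.
$$
Summing over the first index, we find for $j-i\le M-2$ that
$$
W_{ij}=W_{i,j+1}+\sum_{u=i}^{j-2}zq^{u+j+1-a}\,W_{u+1,j+1}\,.
$$

Write this recursion, together with the one for $j-i=M-1$, as $W_s=\sum_{s\to s'}\omega\,W_{s'}$. This defines a directed graph on the letters $\ge(0,a)$. Each letter has one outgoing arrow of weight $\omega=1$. We call the other arrows {\em marked} and label them $(u,j)$.

Let $A_s$ enumerate the infinite paths from $s$ with finitely many marked arrows. Such a path is determined by its labels. They form an arbitrary finite sequence of pairs $(u,j)\ge s$ with $2\le j-u\le M-2$, strictly increasing in both coordinates. When $s=(0,a)$, read $j-a$ as an arm and $u$ as a leg. This identifies the paths with the partitions in $\cA$, so $A=A_{0a}$ is the generating function of $\cA$, with $z$ counting successive ranks.

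Fix $n$ and work modulo $q^{n+1}$. Let $\cP_s$ be the set of finite paths from $(0,a)$ to $s$, with generating function $P_s$. Removing the last arrow gives $P_{s'}=\sum_{s\to s'}P_s\,\omega$ for $s'\ne(0,a)$. If $\sz(s')>n$, then $W_{s'}=Y_{s'}=A_{s'}=1$. Hence the following sum telescopes:
\begin{equation}\label{eqn:tele}
0=\sum_{\sz(s)\le n}P_s\Bigl(W_s-\sum_{s\to s'}\omega\,W_{s'}\Bigr)=W_{0a}-\!\!\sum_{\substack{s\to s'\\ \sz(s)\le n<\sz(s')}}\!\!P_s\,\omega=W_{0a}-A\,.
\end{equation}
Starting the paths elsewhere shows in the same way that $W_s=A_s$ for every $s$.

Now divide~(\ref{eqn:tele}) by $1-z$ and take the coefficient of $z^{n+k}q^n$. From $A$ we get $|\cA_n|$. Zero is a gap of $(0,a)$ exactly when $(0,a)$ is not a side. So by~(\ref{eqn:W}),
$$
\frac{W_{0a}}{1-z}=Y'\prod_{t>0\text{ a gap}}(1-zq^t)\,,
$$
where $Y'$ enumerates the configurations in $\cK_{0a}$ with no side except possibly $(0,a)$.

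As in section~\ref{secBij}, such a configuration with more than $n$ letters and weight at most $n$ has no letter clashing with $(0,a)$. It is therefore an element of $\cY^\circ$ padded with copies of $(0,a)$. Our coefficient is thus that of $q^n$ in
$$
\prod_{t>0\text{ a gap}}(1-q^t)\sum_{\pi\in\cY^\circ}q^{|\pi|}\,,
$$
which is $|\cB_n|$ by Lemma~\ref{lem:product}. This proves $|\cA_n|=|\cB_n|$.

\subsection{From the derivation to a bijection}

\begin{proof}[Proof of Theorem~\ref{thm:AG}]
We may assume $n\ge2$. We go through the derivation again, keeping track of the sets involved.

The infinite product used after~(\ref{eqn:K}) can be avoided. Since $\mu$ ignores all but two sides, (\ref{eqn:K}) still holds bijectively when the other sides are forbidden. Each of its terms is then some $Y_{s'}$ times at most two geometric series, and the multiplier becomes a product of at most $k+1$ factors $1-zq^t$.

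Consider the families $\cP_s\times\cY_{s'}$ with $s'\ge s$, and the families $\cP_s$, $\cY_{0a}$, $\cY^\circ$, $\cA$, $\cB$. A {\em block} is the part of one of these families having a given degree at most $n$ in $q$ and, where $z$ is recorded, a given degree at most $n+k$ in $z$. The relations we used all come from explicit bijections, computable in polynomial time in both directions:
\begin{itemize}
\item Lemma~\ref{lem:mu}, multiplied by $\cP_s$;
\item removal of the last arrow of a path, multiplied by $\cY_{s'}$;
\item the correspondence between $\cA$ and paths, and the triviality of $\cY_{s'}$ for $\sz(s')>n$;
\item padding, and Lemma~\ref{lem:product}.
\end{itemize}
We added polynomially many of these relations. Each coefficient was a product of a monomial and $O(k)$ factors $(1-zq^t)^{\pm1}$ or $(1-q^t)^{\pm1}$. No other property of the generating functions was used.

Taking the coefficient of $z^{n+k}q^n$ therefore gives $n^{O(k)}$ bijections $f_r:L_r\to R_r$, where a negative coefficient simply reverses a bijection. Each $L_r$ and $R_r$ is a disjoint union of $n^{O(k)}$ blocks, and $\sum_r(L_r-R_r)=\cA_n-\cB_n$ as formal sums of blocks. Pair off equal blocks in order of appearance, which takes time $n^{O(k)}$. The maps $f_r$ then combine into one bijection
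$$
f:\cA_n\sqcup C\to\cB_n\sqcup C\,,
$$
where $C$ is a union of $n^{O(k)}$ blocks.

Starting from an element of $\cA_n$, apply $f$ until the result lies in $\cB_n$. Since $f$ is a bijection of finite sets, these orbits are finite and disjoint, and they define a bijection $\cA_n\to\cB_n$. This is the involution principle in the form given by Gordon~\cite{Gor}. The total number of steps over all inputs is at most $|\cA_n|+|C|$.

It remains to bound the blocks. For $s'\ge s$ we have $\cY_{s'}\subset\cY_s$, and concatenation of paths gives $P_sA_s\le A$. So by~(\ref{eqn:W}) and $W_s=A_s$,
$$
P_sY_{s'}\le P_sY_s\le\frac{A}{\prod_{t\text{ a gap of }s}(1-zq^t)}\,.
$$
With Lemma~\ref{lem:product} for $\cY^\circ$, this shows that every block has at most $n^{O(k)}\max_{m\le n}|\cB_m|$ elements.

If $a\ge2$, adding parts equal to $1$ gives $|\cB_m|\le|\cB_n|$ for $m\le n$. If $a=1$, adding parts $2$ and $3$ gives the same for $m\le n-2$, and deleting a largest part then gives $|\cB_{n-1}|\le n|\cB_n|$. Hence $|C|\le n^{O(k)}|\cA_n|$, as required.
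\end{proof}

\section{Connections to other work}

\subsection{Stanton}
The closest work is~\cite{Sta}. The identities~(\ref{eqn:Stanton}), and the passage from them to the products, are due to Stanton. The first half of Procedure~\ref{alg:RR} is the bijection that was missing there, and the second half could be replaced by his Durfee rectangle bijection. The identity behind Lemma~\ref{lem:split} is classical. It is the pentagon relation for the quantum dilogarithm, and its use in the presence of other colours is the unlinking move of~\cite{EKL}. Weighting chords by their crossings goes back to Ismail, Stanton and Viennot~\cite{ISV}.

\subsection{Boulet, Pak, and the involution principle}
Theorems~\ref{thm:RR} and~\ref{thm:AG} give combinatorial proofs of the cases of~(\ref{eqn:AG}) left open in~\cite{Bou}. They do so by a different route, and we do not extend the $(k,m)$-rank.

The proofs in~\cite{Bou,BP,BZ82,BZ89,GM} pass through sets which exceed the sets being matched by a factor exponential in $\sqrt n$. We know of no polynomial bound for the resulting bijections, even on average. Once an identity is known, one can match its two sides in polynomial time by ranking them, but this proves nothing; see~\cite{Pak18} on the complexity of bijections. Guo, Shen, Liu and Zhi~\cite{GSLZ} recently obtained a Rogers-Ramanujan bijection by choosing a perfect matching in the support of a matrix of Gr\"obner normal forms.

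Putting emitted letters back, as in Lemma~\ref{lem:product}, is in the spirit of Glaisher's bijection and O'Hara's algorithm~\cite{OH}.

\subsection{Cylindric partitions}
Corteel~\cite{Cor} proved the Rogers-Ramanujan identities bijectively with both sides divided by $(q)_\infty$. She used cylindric partitions, which Foda and Welsh~\cite{FW} had related to~(\ref{eqn:AG}). Equation~(\ref{eqn:K}) is the recursion of Corteel and Welsh~\cite{CW} for cylindric partitions with two rows, and the passage from $C$ to $C^+$ is modelled on the straightening of $2\times2$ minors. The advantage of chords is that the unwanted factor $1/(q)_\infty$ is carried, apart from the gaps, by the sides. These clash with nothing and can simply be left out.

\section{Further questions}

For $M=5$ and $a=2$, the set $\cY_{02}$ is the set $\cF_0$ of section~\ref{secDef}. The map $T_j$ can be viewed as $\mu$, with every side that it creates inserted again as an ordinary letter. This works because each letter has just one gap, equal to its own size when the letter is not a side. For $k\ge3$ there are $k-1$ gaps, and we have not found the corresponding insertion. Is there a bijection for all of~(\ref{eqn:AG}) that avoids the involution principle altogether?

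The first bumping rule calls insertion twice, and our count controls only the total cost over all partitions of $n$. Is the number of bumps in Procedure~\ref{alg:RR} bounded by a polynomial in $n$ for every input?

\begin{thebibliography}{99}

\bibitem{And72} G.~E. Andrews, Sieves in the theory of partitions, \emph{Amer. J. Math.} 94 (1972), 1214--1230.

\bibitem{And74} G.~E. Andrews, An analytic generalization of the Rogers-Ramanujan identities for odd moduli, \emph{Proc. Nat. Acad. Sci. U.S.A.} 71 (1974), 4082--4085.

\bibitem{Bou} C. Boulet, Dyson's new symmetry and generalized Rogers-Ramanujan identities, arXiv:math/0607138.

\bibitem{BP} C. Boulet and I. Pak, A combinatorial proof of the Rogers-Ramanujan and Schur identities, \emph{J. Combin. Theory Ser. A} 113 (2006), 1019--1030.

\bibitem{Bre} D.~M. Bressoud, Lattice paths and the Rogers-Ramanujan identities, in \emph{Number Theory, Madras 1987}, Lecture Notes in Math. 1395, Springer, 1989, 140--172.

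\bibitem{BZ82} D.~M. Bressoud and D. Zeilberger, A short Rogers-Ramanujan bijection, \emph{Discrete Math.} 38 (1982), 313--315.

\bibitem{BZ89} D.~M. Bressoud and D. Zeilberger, Generalized Rogers-Ramanujan bijections, \emph{Adv. Math.} 78 (1989), 42--75.

\bibitem{Bur81} W.~H. Burge, A correspondence between partitions related to generalizations of the Ramanujan-Rogers identities, \emph{Discrete Math.} 34 (1981), 9--15.

\bibitem{Bur82} W.~H. Burge, A three-way correspondence between partitions, \emph{European J. Combin.} 3 (1982), 195--213.

\bibitem{Cor} S. Corteel, Rogers-Ramanujan identities and the Robinson-Schensted-Knuth correspondence, \emph{Proc. Amer. Math. Soc.} 145 (2017), 2011--2022.

\bibitem{CW} S. Corteel and T. Welsh, The $A_2$ Rogers-Ramanujan identities revisited, \emph{Ann. Comb.} 23 (2019), 683--694.

\bibitem{EKL} T. Ekholm, P. Kucharski and P. Longhi, Multi-cover skeins, quivers, and 3d $\mathcal N=2$ dualities, \emph{J. High Energy Phys.} 2020, no.~2, 018.

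\bibitem{FW} O. Foda and T.~A. Welsh, Cylindric partitions, $W_r$ characters and the Andrews-Gordon-Bressoud identities, \emph{J. Phys. A} 49 (2016), 164004.

\bibitem{GIS} K. Garrett, M.~E.~H. Ismail and D. Stanton, Variants of the Rogers-Ramanujan identities, \emph{Adv. in Appl. Math.} 23 (1999), 274--299.

\bibitem{GM} A.~M. Garsia and S.~C. Milne, A Rogers-Ramanujan bijection, \emph{J. Combin. Theory Ser. A} 31 (1981), 289--339.

\bibitem{Gor} B. Gordon, Sieve-equivalence and explicit bijections, \emph{J. Combin. Theory Ser. A} 34 (1983), 90--93.

\bibitem{GSLZ} J. Guo, H. Shen, J. Liu and L. Zhi, A solution to Iima--Yoshino Problem 2.3, arXiv:2609.06477.

\bibitem{ISV} M.~E.~H. Ismail, D. Stanton and G. Viennot, The combinatorics of $q$-Hermite polynomials and the Askey-Wilson integral, \emph{European J. Combin.} 8 (1987), 379--392.

\bibitem{OH} K.~M. O'Hara, Bijections for partition identities, \emph{J. Combin. Theory Ser. A} 49 (1988), 13--25.

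\bibitem{Pak06} I. Pak, Partition bijections, a survey, \emph{Ramanujan J.} 12 (2006), 5--75.

\bibitem{Pak18} I. Pak, Complexity problems in enumerative combinatorics, in \emph{Proc. ICM 2018}, vol.~IV, World Scientific, 2018.

\bibitem{Sta} D. Stanton, Partial sums of Rogers-Ramanujan functions, arXiv:2611.26719.

\end{thebibliography}

\end{document}
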